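# The Commensurators of Free Groups, Free Products and Surface Groups: Automorphisms and Rigidity

Claude

*Autonomous unpublished manuscript*

## Contents

Part I. Background (Sections 0–2)

Part II. Subgroups that normalize (Section 3)

Part III. Subgroups that commensurate — proof of Theorem 3 (Sections 4–6)

Part IV. Examples (Section 7)

# Part I. Background

## 0. Introduction.

The abstract commensurator $\operatorname{Comm}(\Gamma)$ of a group $\Gamma$ consists of the isomorphisms between finite index subgroups of $\Gamma$, where two are identified if they agree on a subgroup of finite index. For many lattices in Lie groups, rigidity theorems turn it into a familiar object. For free groups and surface groups it is much larger and less well understood. It contains the automorphism group of every finite index subgroup, and it is not finitely generated [2]. For a surface group it is the baseleaf preserving mapping class group of the universal hyperbolic solenoid [11].

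In this paper we find the automorphisms of these commensurators, and we solve the isomorphism problem for a class of commensurators that includes them. The ideas are all visible in one case, which we describe first.

Let $F$ be a non-abelian free group of finite rank. We prove that every automorphism of $\operatorname{Comm}(F)$ is inner. The finite index subgroups of $F$ can be thought of as a local structure at the identity, and $\operatorname{Comm}(F)$ as the group of germs of its symmetries. An automorphism that respects this structure is easily seen to be inner. The difficulty is that an abstract automorphism has no evident reason to respect it. All we know about the image $\Lambda$ of $F$ is that it is commensurated and isomorphic to $F$. We show that every infinite, finitely generated, commensurated subgroup $\Lambda$ of $\operatorname{Comm}(F)$ is commensurable with $F$.

There are two steps. The first shows that $\Lambda$ normalizes a finite index subgroup of $F$. Because $\Lambda$ is finitely generated, it can disturb $F$ at only finitely many primes. In an arithmetic group such a disturbance can be real, as $PSL_n(\mathbf Z[1/p])$ shows. A free group behaves differently. A cyclic cover whose degree is a new prime has automorphisms that mix the primes together, and this removes the disturbance. The second step shows that a commensurated group of automorphisms is virtually inner.

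Both steps use only cyclic covers and twists. They therefore apply to surface groups, and to every finitely generated, residually finite group with infinitely many ends.

## 1. Statements, history and outline.

Two subgroups of a group are *commensurable* if their intersection has finite index in each. A subgroup $\Lambda$ is *commensurated by* $G$ if $g\Lambda g^{-1}$ is commensurable with $\Lambda$ for all $g\in G$. Two groups $\Gamma$ and $\Delta$ are *virtually isomorphic* if there is an isomorphism $f$ between finite index subgroups of them. Such an $f$ induces an isomorphism $f_*:\operatorname{Comm}(\Gamma)\to\operatorname{Comm}(\Delta)$.

The *virtual center* of $\Gamma$ is the set of elements with finite conjugacy class. It is the kernel of the map $\Gamma\to\operatorname{Comm}(\Gamma)$ given by conjugation. When it is trivial, we regard $\Gamma$ as a subgroup of $\operatorname{Comm}(\Gamma)$. Following [1], we let $\operatorname{AComm}(\Gamma)$ be the subgroup generated by the images of $\operatorname{Aut}(U)$, where $U$ runs over the finite index subgroups of $\Gamma$.

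We call a group *admissible* if it is one of the following:

(1) a free product $A*F_r$, where $F_r$ is free of finite rank $r\ge2$ and $A$ is any finitely generated group, possibly trivial;

(2) the fundamental group of a closed orientable surface of genus at least 2.

Admissible groups have trivial virtual center. In our main result only one of the two groups needs to be admissible.

**THEOREM 1.** *Let $\Gamma$ be admissible and let $\operatorname{AComm}(\Gamma)\le G\le\operatorname{Comm}(\Gamma)$. Let $\Delta$ be any finitely generated group with trivial virtual center and let $\Delta\le H\le\operatorname{Comm}(\Delta)$. Then every isomorphism $G\to H$ is the restriction of $f_*$ for some isomorphism $f$ between finite index subgroups of $\Gamma$ and $\Delta$. In particular,*

(i) *conjugation identifies the normalizer of $G$ in $\operatorname{Comm}(\Gamma)$ with $\operatorname{Aut}(G)$,*

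(ii) *$\operatorname{Comm}(\Gamma)$ is complete, that is, it has trivial center and no outer automorphisms, and*

(iii) *$\operatorname{Comm}(\Gamma)\cong\operatorname{Comm}(\Delta)$ if and only if $\Gamma$ and $\Delta$ are virtually isomorphic.*

**COROLLARY 1.1.** *Let $F$ be a non-abelian free group of finite rank. Every non-trivial normal subgroup of $\operatorname{Comm}(F)$ has automorphism group $\operatorname{Comm}(F)$, and no two of these subgroups are isomorphic. The outer automorphism group of the simple group $\operatorname{AComm}(F)$ is free abelian of infinite rank.*

**COROLLARY 1.2.** *Let each of $\Gamma$ and $\Delta$ be either a cocompact Fuchsian group or a finitely generated, residually finite group with infinitely many ends. Then $\operatorname{Comm}(\Gamma)$ is complete, and it is isomorphic to $\operatorname{Comm}(\Delta)$ if and only if $\Gamma$ and $\Delta$ are virtually isomorphic.*

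These follow from an algebraic characterization of $\Gamma$ inside its commensurator.

**THEOREM 2.** *Let $\Gamma$ be admissible. A finitely generated subgroup of $\operatorname{Comm}(\Gamma)$ that is commensurated by $\operatorname{AComm}(\Gamma)$ is either finite or commensurable with $\Gamma$.*

The first of the two steps in the introduction is the following.

**THEOREM 3.** *Let $\Gamma$ be admissible. A finitely generated subgroup of $\operatorname{Comm}(\Gamma)$ that is commensurated by $\operatorname{AComm}(\Gamma)$ normalizes a finite index subgroup of $\Gamma$.*

Section 2 collects the properties of admissible groups that we need. Part II derives the other results from Theorem 3, and Part III proves Theorem 3. Part IV shows that the hypotheses cannot simply be omitted.

The closest earlier work is that of Barnea, Ershov, Le Boudec, Reid, Vannacci and Weigel [1]. They consider the $p$-commensurator $\operatorname{Comm}_p(F)$, in which only subgroups that are open in the pro-$p$ topology are allowed. They solve the isomorphism problem for these groups and prove that they have no outer automorphisms [1, Theorems D and E]. To our knowledge, the automorphism group of the full commensurator was not known for free groups or for surface groups. Our argument needs arbitrarily large primes, so it does not recover their theorems.

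We use two recent results, both only in Corollary 1.1. The group $\operatorname{AComm}(F)$ is simple and lies in every non-trivial normal subgroup of $\operatorname{Comm}(F)$ [1, Theorem A]. The quotient $\operatorname{Comm}(F)/\operatorname{AComm}(F)$ is free abelian of infinite rank, by Le Boudec [8, Theorem 2]. The paper [8] also compares the commensurators of free groups and surface groups, and we claim no priority for the fact that these two groups are different.

The question answered by Theorem 2 is studied by Le Boudec and Reid [9] for a different kind of commensurator, that of a cocompact lattice inside a totally disconnected group such as the automorphism group of a tree. Older relatives of Theorem 1 are the completeness of $\operatorname{Aut}(F)$, due to Dyer and Formanek [5], and the computation of the commensurator of $\operatorname{Aut}(F_N)$ by Bridson and Wade [3].

Some of the ingredients are borrowed. Lemma 5.1 is an elementary form of the fact that a compactly generated, totally disconnected group has finite local prime content modulo a compact normal subgroup; see [4]. A related count of primes is behind the failure of finite generation in [2]. Lemma 2.3 goes back to Greenberg [7] for Fuchsian groups.

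We do not classify the commensurated subgroups that are not finitely generated, and we say nothing about one-ended hyperbolic groups other than virtual surface groups.

## 2. Properties of admissible groups.

We use standard facts about free products and trees from [10] and [12], and about surfaces from [6]. A finitely generated group has only finitely many subgroups of a given finite index. Thus each of its finite index subgroups contains a characteristic one of finite index.

**LEMMA 2.1.** *Let $\Gamma$ be finitely generated with trivial virtual center, and let $U$ have finite index in $\Gamma$.*

(i) *If $c\in\operatorname{Comm}(\Gamma)$ is represented by $f$, then $cgc^{-1}=f(g)$ for all $g$ in the domain of $f$. In particular, $\Gamma$ is commensurated by $\operatorname{Comm}(\Gamma)$.*

(ii) *The centralizer of $U$ in $\operatorname{Comm}(\Gamma)$ is trivial, and its normalizer is $\operatorname{Aut}(U)$.*

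(iii) *$\operatorname{Comm}(U)=\operatorname{Comm}(\Gamma)$ and $\operatorname{AComm}(U)=\operatorname{AComm}(\Gamma)$.*

PROOF: Item (i) follows from the definitions, and (ii) follows from (i). For (iii), note that an automorphism of a finite index subgroup $W$ preserves a characteristic finite index subgroup of $W$ that lies in $U$. ∎

The group $A*F_r$ acts minimally on a tree with trivial edge stabilizers. The quotient graph has one vertex and $r$ edges, and the vertex group is $A$. We call this its *standard tree*.

**LEMMA 2.2.**

(i) *Admissible groups have trivial virtual center.*

(ii) *A finite index subgroup of an admissible group is admissible. A proper finite index subgroup of $A*F_r$ has the form $A'*F_{r'}$ with $r'\ge3$.*

(iii) *A finitely generated, residually finite group with infinitely many ends has an admissible subgroup of finite index.*

PROOF: The centralizer of a non-trivial element of an admissible group is cyclic or lies in a conjugate of $A$. It therefore has infinite index, which gives (i).

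Item (ii) is clear for surfaces. The quotient of the standard tree by a subgroup of index $n$ has $nr$ edges and at most $n$ vertices. Its fundamental group is a free factor of the subgroup and has rank at least $n(r-1)+1$.

For (iii), the theorem of Stallings [13] gives a splitting over a finite subgroup. A normal finite index subgroup that meets this finite subgroup trivially is a free product $A_1*A_2$ of non-trivial groups, not both of order 2. After renumbering, residual finiteness gives finite quotients $Q_i$ of $A_i$ with $|Q_1|\ge2$ and $|Q_2|\ge3$. The kernel of the map to $Q_1\times Q_2$ has a free factor that is free of rank $(|Q_1|-1)(|Q_2|-1)\ge2$. ∎

**LEMMA 2.3.** *Let $\Gamma$ be admissible and let $D\le\Gamma$ be finitely generated and commensurated by $\Gamma$. Then $D$ is finite or of finite index.*

PROOF: First let $\Gamma=A*F_r$ act on its standard tree. Suppose $D$ fixes a vertex $v$, and choose $g\in\Gamma$ with $gv\ne v$. Then $D\cap gDg^{-1}$ fixes an edge and is trivial, so $D$ is finite.

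If $D$ fixes no vertex, then it contains a hyperbolic element and acts cocompactly on the union of the axes of its hyperbolic elements. This subtree is the same for commensurable subgroups. So it is $\Gamma$-invariant, and it is the whole tree. Since $\Gamma$ acts freely on edges, $D$ has finite index.

Now let $\Gamma$ be a surface group. A non-trivial $D$ is convex cocompact. Its limit set is the same for commensurable subgroups, so it is $\Gamma$-invariant and is the whole circle. Thus $D$ is cocompact and has finite index. ∎

The next lemma is the only property of admissible groups that Part III uses, apart from finite generation and trivial virtual center.

**LEMMA 2.4.** *Let $\Gamma$ be admissible and let $q$ be a prime. There are a generating set $\{t\}\cup X$ of $\Gamma$, a subgroup $U$ of index $q$, an automorphism $\alpha$ of $U$ and an element $u\in U$ such that*

(a) *$t^q$ and the elements of $X$ lie in $U$ and are fixed by $\alpha$, and*

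(b) *the orbit of $z=u^{-1}\alpha(u)$ under $\operatorname{Aut}(U)$ generates $U$.*

PROOF: In the free product case, write $\Gamma=A_1*\langle t\rangle$, where $A_1$ has an infinite cyclic free factor $\langle y\rangle$. Let $X$ generate $A_1$. The kernel of the map to $\mathbf Z/q$ that kills $A_1$ and sends $t$ to 1 is
$$U=\langle t^q\rangle*A_1*tA_1t^{-1}*\cdots*t^{q-1}A_1t^{1-q}.$$
The element $u=tyt^{-1}$ generates a free factor of $U$ with a complement that contains $t^q$ and $A_1$. Let $\alpha$ fix this complement and send $u$ to $uy$. Then (a) holds and $z=y$. We can also write $U=B*\langle y\rangle$. The orbit of $y$ contains $yb$ for every $b\in B$, which gives (b).

In the surface case, let $S$ be the result of cutting the surface along a non-separating simple closed curve $\delta$. Put the base point in the interior of $S$. Let $X$ generate $\pi_1(S)$ and let $t$ be a simple loop that crosses $\delta$ once. Let $U$ be the kernel of intersection number with $\delta$ modulo $q$.

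The corresponding cover is a cyclic chain of copies $S_0,\dots,S_{q-1}$ of $S$, with the base point in $S_0$. The lift of $t^q$ meets $S_1$ in a simple arc joining the two boundary components. Since $S$ has positive genus, $S_1$ contains a non-separating simple closed curve $\gamma$ that misses this arc. Let $\alpha$ be induced by the Dehn twist about $\gamma$. Then (a) holds.

Let $u$ be a loop that crosses $\gamma$ once. Then $z$ is freely homotopic to $\gamma^{\pm1}$. Up to inversion, the orbit of $z$ contains every element that is freely homotopic to a non-separating simple closed curve. These include the standard generators of $U$. ∎

# Part II. Subgroups that normalize

## 3. Proof of Theorems 1 and 2 from Theorem 3.

Throughout this section we assume Theorem 3. Let $\Gamma$ be admissible, and let $\Lambda\le\operatorname{Comm}(\Gamma)$ be finitely generated and commensurated by $\operatorname{AComm}(\Gamma)$.

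By Theorem 3 and Lemmas 2.1 and 2.2, we may replace $\Gamma$ by a finite index subgroup and assume that $\Lambda\le\operatorname{Aut}(\Gamma)$. In the free product case, we pass to a proper characteristic subgroup of finite index so that $r\ge3$. Our aim is the following.

**PROPOSITION 3.1.** *The image of $\Lambda$ in $\operatorname{Out}(\Gamma)$ is finite.*

We will find many automorphisms that $\Lambda$ virtually centralizes. Let $Z$ be the set of those $c\in\operatorname{AComm}(\Gamma)$ with the following property. For every finite index subgroup $W$ of $\Gamma$, there is a finite index subgroup $\Lambda_0$ of $\Lambda$ such that

(3-1) $\qquad\lambda c\lambda^{-1}\in cW$ for all $\lambda\in\Lambda_0$.

**LEMMA 3.2.** *The set $Z$ is a normal subgroup of $\operatorname{AComm}(\Gamma)$ that contains $\Gamma$.*

PROOF: Let $W$ be given. In each computation below, $W_1$ is a sufficiently small finite index subgroup of $\Gamma$, and $\lambda$ runs over a suitable finite index subgroup of $\Lambda$.

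Let $c,d\in Z$. If $d^{-1}W_1d\le W$, then $\lambda cd\lambda^{-1}\in cW_1dW\subseteq cdW$. If $cW_1c^{-1}\le W$, then $\lambda c^{-1}\lambda^{-1}\in W_1c^{-1}\subseteq c^{-1}W$.

Let $a\in\operatorname{AComm}(\Gamma)$ and take $aW_1a^{-1}\le W$. Let $\Lambda_1$ satisfy (3-1) for $c$ and $W_1$. Since $a$ commensurates $\Lambda$, the group $\Lambda\cap a\Lambda_1a^{-1}$ has finite index in $\Lambda$. Its elements conjugate $aca^{-1}$ into $acW_1a^{-1}\subseteq aca^{-1}W$. So $Z$ is normal.

Finally, let $W_1\le W$ be characteristic in $\Gamma$. The kernel of the action of $\Lambda$ on the finite group $\Gamma/W_1$ satisfies (3-1) for every $c\in\Gamma$. ∎

We use $Z$ through the following consequence of (3-1).

(3-2) *If $W$ has finite index in $\Gamma$ and $\theta\in Z\cap\operatorname{Aut}(W)$, then a finite index subgroup of $\Lambda$ normalizes $W$ and commutes with $\theta$ in $\operatorname{Out}(W)$.*

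PROOF OF PROPOSITION 3.1 FOR SURFACE GROUPS: We identify outer automorphism groups with extended mapping class groups. Let $\delta$ be a non-separating simple closed curve, and let $W$ be the kernel of intersection number with $\delta$ modulo 2. In the double cover, $\delta$ has two disjoint lifts $\delta_1$ and $\delta_2$. They are not isotopic, since each side of $\delta_1\cup\delta_2$ has positive genus.

Let $\tau\in\operatorname{Aut}(W)$ represent the Dehn twist $T_{\delta_1}$. An element $\sigma\in\Gamma-W$ acts on $W$ by conjugation and represents the deck transformation. By Lemma 3.2, the commutator $\theta=\tau\sigma\tau^{-1}\sigma^{-1}$ lies in $Z$. It represents $T_{\delta_1}T_{\delta_2}^{-1}$.

A mapping class that commutes with this multitwist preserves the pair $\{\delta_1,\delta_2\}$ up to isotopy. By (3-2), a finite index subgroup of $\Lambda$ preserves this pair, and so fixes the unoriented class of $\delta$. Apply this to finitely many non-separating curves that fill the surface. Their common stabilizer in $\operatorname{Out}(\Gamma)$ is finite by the Alexander method. ∎

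For free products we need a substitute for the fact about multitwists. Let $W=B*\langle x\rangle$ with $x$ of infinite order. For $b\in B$, let $\rho_b$ be the automorphism that fixes $B$ pointwise and sends $x$ to $xb$. The map $b\mapsto\rho_b$ is a homomorphism. If $\beta\in\operatorname{Aut}(B)$ is extended to $W$ by fixing $x$, then

(3-3) $\qquad\beta\rho_b\beta^{-1}=\rho_{\beta(b)}$.

**LEMMA 3.3.** *Let $B$ be infinite and finitely generated with trivial virtual center. If $\lambda\in\operatorname{Aut}(W)$ commutes in $\operatorname{Out}(W)$ with every $\rho_b$, then $\lambda$ agrees on $B$ with an inner automorphism of $W$.*

PROOF: Each element of $W$ has a unique normal form
$$b_0x^{\epsilon_1}b_1\cdots x^{\epsilon_n}b_n,$$
where $\epsilon_i=\pm1$, $b_i\in B$, and $b_i\neq1$ whenever $0<i<n$ and $\epsilon_i=-\epsilon_{i+1}$. The automorphism $\rho_b$ keeps the exponents. It multiplies $b_i$ on the left by $b$ if $\epsilon_i=1$, and on the right by $b^{-1}$ if $\epsilon_{i+1}=-1$.

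If $0<i<n$ and $\epsilon_i=1$, then the new letter is either $bb_i$, or $bb_ib^{-1}$ with $b_i\ne1$. Since $B$ is infinite with trivial virtual center, we get:

(3-4) *such a letter takes infinitely many values as $b$ varies.*

A conjugacy class that misses $B$ is represented by a cyclically reduced word $x^{\epsilon_1}b_1\cdots x^{\epsilon_n}b_n$ with $n\geq1$, unique up to cyclic permutation. The same rules hold for such words with indices taken modulo $n$. After inverting the class we may assume that some $\epsilon_i=1$. By (3-4), the class is moved by some $\rho_b$. So the conjugacy classes fixed by all the $\rho_b$ are exactly those that meet $B$.

It follows that $\lambda$ permutes these classes. Thus every element of $\lambda(B)$ fixes a vertex of the Bass–Serre tree with vertex group $B$ and stable letter $x$. Since $\lambda(B)$ is finitely generated, it fixes a vertex, so it is conjugate into $B$. The same holds for $\lambda^{-1}(B)$. Since $B$ is malnormal in $W$, we may compose $\lambda$ with an inner automorphism and assume that $\lambda(B)=B$.

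Now $\lambda\rho_b\lambda^{-1}$ and $\rho_b$ both fix $B$ pointwise, and they differ by an inner automorphism. The centralizer of $B$ in $W$ is trivial, so they are equal. Hence
$$\rho_b(\lambda(x))=\lambda(x)\lambda(b)\qquad\text{for all }b\in B.$$

Write $\lambda(x)$ in normal form. We have $n\ge1$ because $\lambda$ is onto. The right side of the equation differs from $\lambda(x)$ only in its last letter. Since $b_0$ does not change, we have $\epsilon_1=1$. Then (3-4) forces $n=1$. Comparing last letters gives $bb_1=b_1\lambda(b)$, so $\lambda(b)=b_1^{-1}bb_1$. ∎

PROOF OF PROPOSITION 3.1 FOR FREE PRODUCTS: Absorbing extra free generators into $A$, write $\Gamma=A*F(t,x,y)$. Let $W$ be the kernel of the map to $\mathbf Z/2$ that sends $t$ to 1 and kills $A$, $x$ and $y$. With $x'=txt^{-1}$ and $y'=tyt^{-1}$, we have
$$W=B*\langle x\rangle,\qquad B=A*tAt^{-1}*F(t^2,y,x',y').$$

We claim that every $\rho_b$ lies in $Z$. The automorphism $\rho'=t\rho_yt^{-1}$ of $W$ sends $x'$ to $x'y'$ and fixes $tBt^{-1}$. The latter contains $A$, $tAt^{-1}$, $t^2$, $x$, $y$ and $y'$. Let $\mu$ send $y$ to $yy'$ and fix $x$ and the other displayed generators and factors of $B$. Then $\mu$ commutes with $\rho'$.

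Since $t\in Z$, the images of $\rho_y$ and $\rho'$ in $\operatorname{AComm}(\Gamma)/Z$ are equal. So in this quotient $\mu$ commutes with $\rho_y$, and (3-3) gives $\rho_{yy'}=\rho_y$ there. Thus $\rho_{y'}\in Z$.

By (3-3), the set of $b$ with $\rho_b\in Z$ is a characteristic subgroup of $B$. It contains $y'$, which generates a free factor of $B$. So it contains $y'b$ for every $b$ in a complementary factor, and it is all of $B$. This proves the claim.

Apply (3-2) to the $\rho_b$ with $b$ in a finite generating set of $B$. We get a finite index subgroup $\Lambda_0$ of $\Lambda$ whose elements satisfy the hypothesis of Lemma 3.3. After composition with an inner automorphism, each $\lambda\in\Lambda_0$ is an automorphism of $\Gamma$ that fixes $B$ pointwise.

Such an automorphism fixes $t^2$. The only square root of $t^2$ in $\Gamma$ is $t$, so it fixes $t$. It also fixes $A$, $y$ and $x'=txt^{-1}$, so it is the identity. Thus $\Lambda_0\le\Gamma$. ∎

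PROOF OF THEOREM 2 FROM THEOREM 3: By Proposition 3.1, the group $\Lambda\cap\Gamma$ has finite index in $\Lambda$. So it is finitely generated and commensurated by $\Gamma$. Lemma 2.3 finishes the proof. ∎

PROOF OF THEOREM 1 FROM THEOREM 2: Let $\phi:G\to H$ be an isomorphism. The group $\Delta$ is infinite, since otherwise $\Delta$ and $H$ would be trivial. Thus $\Lambda=\phi^{-1}(\Delta)$ is infinite, finitely generated and commensurated by $G$. By Theorem 2, it is commensurable with $\Gamma$. So $\phi$ restricts to an isomorphism $f$ from $\Gamma\cap\Lambda$ to a finite index subgroup of $\Delta$.

Let $c\in G$. For all $g$ in a finite index subgroup of $\Gamma\cap\Lambda$, we have $cgc^{-1}\in\Gamma\cap\Lambda$ and
$$\phi(c)f(g)\phi(c)^{-1}=f(cgc^{-1})=f_*(c)f(g)f_*(c)^{-1}.$$
By Lemma 2.1(ii), we get $\phi(c)=f_*(c)$.

Taking $\Delta=\Gamma$ and $H=G$ shows that the normalizer of $G$ maps onto $\operatorname{Aut}(G)$. The map is injective by Lemma 2.1(ii). This proves (i), and (ii) and (iii) follow. ∎

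PROOF OF THE COROLLARIES: By the results of [1] and [8] quoted in Section 1, the non-trivial normal subgroups of $\operatorname{Comm}(F)$ are exactly the subgroups that contain $\operatorname{AComm}(F)$. Theorem 1 shows that each has automorphism group $\operatorname{Comm}(F)$. It also shows that two isomorphic ones are conjugate, hence equal. In particular,
$$\operatorname{Out}(\operatorname{AComm}(F))\cong\operatorname{Comm}(F)/\operatorname{AComm}(F).$$
This gives Corollary 1.1. The groups in Corollary 1.2 have admissible subgroups of finite index, by Lemma 2.2(iii) in the case of infinitely many ends. So Theorem 1 applies to their commensurators. ∎

# Part III. Subgroups that commensurate — proof of Theorem 3

In this part, $\Gamma$ is admissible and $C=\operatorname{Comm}(\Gamma)$. The subgroup $\Lambda\le C$ is finitely generated and commensurated by $\operatorname{AComm}(\Gamma)$. We will bound the indices $[\Gamma:\Gamma\cap\lambda\Gamma\lambda^{-1}]$ uniformly in $\lambda\in\Lambda$. To do so, we first get a bound for a closed normal subgroup of the profinite completion. We then use automorphisms to spread that subgroup over an open one.

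## 4. Bounded subgroups.

Let $\widehat\Gamma$ be the profinite completion of $\Gamma$. We do not need $\Gamma\to\widehat\Gamma$ to be injective, and we use the same letter for an element and its image. If $U$ has finite index in $\Gamma$, then $\widehat U$ is an open subgroup of $\widehat\Gamma$. Each $\alpha\in\operatorname{Aut}(U)$ induces an automorphism $\hat\alpha$ of $\widehat U$.

Consider the left action of $C$ on $C/\Gamma$. The stabilizer in $\Gamma$ of the point $c\Gamma$ is $\Gamma\cap c\Gamma c^{-1}$. So all $\Gamma$-orbits are finite, and the action of $\Gamma$ extends to a continuous action of $\widehat\Gamma$. A subgroup of $\Gamma$ has the same orbits as its closure. The stabilizer of a point in $\widehat\Gamma$ is the closure of its stabilizer in $\Gamma$.

We call a closed subgroup $R$ of $\widehat\Gamma$ *bounded* if
$$\sup_{\lambda\in\Lambda}|R\cdot\lambda\Gamma|<\infty.$$
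This is a condition on the sizes of orbits. Unlike the condition that $R$ fix all the points $\lambda\Gamma$, it survives finite index changes in $\Gamma$ and $\Lambda$.

**LEMMA 4.1.** *If $R$ is bounded and $c\in C$, then $\sup_{\lambda\in\Lambda}|R\cdot\lambda c\Gamma|<\infty$.*

PROOF: Let $p=\lambda\Gamma$ and $p'=\lambda c\Gamma$. The stabilizer of $p$ in $C$ is $\lambda\Gamma\lambda^{-1}$. The orbit of $p'$ under this group has size $k=[\Gamma:\Gamma\cap c\Gamma c^{-1}]$, which does not depend on $\lambda$. So the orbit of $p'$ under the stabilizer of $p$ in $\Gamma$ has at most $k$ points. The same is then true for the stabilizers of $p$ in $\widehat\Gamma$ and in $R$. Thus $|R\cdot p'|\le k\,|R\cdot p|$. ∎

**LEMMA 4.2.** *Let $U$ have finite index in $\Gamma$ and let $\alpha\in\operatorname{Aut}(U)$. If $R\le\widehat U$ is bounded, then so is $\hat\alpha(R)$.*

PROOF: For $g\in U$ and $p\in C/\Gamma$, Lemma 2.1(i) gives $\hat\alpha(g)\cdot\alpha p=\alpha(g\cdot p)$. By continuity, this holds for all $g\in\widehat U$. So
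$$|\hat\alpha(R)\cdot\lambda\Gamma|=|R\cdot\alpha^{-1}\lambda\Gamma|.$$
Since $\alpha$ commensurates $\Lambda$, the group $\alpha^{-1}\Lambda\alpha$ lies in finitely many cosets $\Lambda c_1,\dots,\Lambda c_m$. Thus $\alpha^{-1}\lambda=\lambda'c_i\alpha^{-1}$ for some $\lambda'\in\Lambda$ and some $i$. Now apply Lemma 4.1 to the finitely many elements $c_i\alpha^{-1}$. ∎

**LEMMA 4.3.** *If $R_1$ and $R_2$ are bounded normal subgroups of $\widehat U$, then so is $R_1R_2$.*

PROOF: The product is a compact normal subgroup. The orbit $R_1R_2\cdot p$ is the union of the $R_1$-orbits of the points of $R_2\cdot p$. Since $R_1$ is normal, each of these has size $|R_1\cdot p|$. So $|R_1R_2\cdot p|\le|R_1\cdot p|\,|R_2\cdot p|$. ∎

## 5. Finitely many primes.

This is the only section of Part III that uses the finite generation of $\Lambda$.

**LEMMA 5.1.** *There are a bounded normal subgroup $R$ of $\widehat\Gamma$ and an integer $e\geq1$ with the following property. For every prime $q$ not dividing $e$ and every $g\in\widehat\Gamma/R$, the element $g$ lies in the closure of $\langle g^q\rangle$.*

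PROOF: Let $S$ be a finite symmetric generating set of $\Lambda$. Each $\Gamma\cap s\Gamma s^{-1}$ has finite index in $\Gamma$. So there is an $e\ge1$ such that $s^{-1}g^es\in\Gamma$ for all $s\in S$ and $g\in\Gamma$. If $\lambda$ is a product of $k$ elements of $S$, then induction gives
$$\lambda^{-1}g^{e^k}\lambda\in\Gamma\qquad\text{for all }g\in\Gamma.$$

Thus every $e^k$-th power in $\Gamma$ fixes the point $\lambda\Gamma$. The set of these powers is invariant under conjugation, so they fix the whole $\Gamma$-orbit of $\lambda\Gamma$. The finite permutation group induced on this orbit therefore has exponent dividing $e^k$.

Let $R$ be the kernel of the action of $\widehat\Gamma$ on the union of these orbits, over all $\lambda\in\Lambda$. It fixes every $\lambda\Gamma$, so it is bounded. The quotient $\widehat\Gamma/R$ is an inverse limit of finite groups of order prime to $q$. In each of them, every element is a power of its $q$-th power. ∎

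## 6. Mixing the primes.

We now prove Theorem 3. Take $R$ and $e$ from Lemma 5.1, and let $q$ be a prime that does not divide $e$. Take $t$, $X$, $U$, $\alpha$, $u$ and $z$ from Lemma 2.4. Let $J$ be the closed subgroup of $\widehat U$ generated by $t^q$ and $X$. It is fixed pointwise by $\hat\alpha$.

The image of $J$ in $\widehat\Gamma/R$ is closed and contains $X$. By Lemma 5.1 it also contains $t$. So $\widehat\Gamma=JR$. Since $J\le\widehat U$, we get

(6-1) $\qquad\widehat U=JR_0$, where $R_0=R\cap\widehat U$.

The group $R_0$ is bounded and normal in $\widehat U$. By (6-1), we can write $u=jr$ with $j\in J$ and $r\in R_0$. Then
$$z=u^{-1}\alpha(u)=r^{-1}j^{-1}j\,\hat\alpha(r)=r^{-1}\hat\alpha(r).$$
So $z$ lies in $R_1=R_0\,\hat\alpha(R_0)$. This is a bounded normal subgroup of $\widehat U$ by Lemmas 4.2 and 4.3.

Since $U$ is finitely generated, Lemma 2.4(b) gives $\beta_1,\dots,\beta_m\in\operatorname{Aut}(U)$ such that the elements $\beta_i(z)$ generate $U$. The product
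$$\hat\beta_1(R_1)\cdots\hat\beta_m(R_1)$$
is a closed subgroup of $\widehat U$ that contains these elements. So it equals $\widehat U$. By Lemmas 4.2 and 4.3 again, $\widehat U$ is bounded.

This says that the indices $[U:U\cap\lambda\Gamma\lambda^{-1}]$ are bounded independently of $\lambda\in\Lambda$. Since $U$ is finitely generated, only finitely many different subgroups $U\cap\lambda\Gamma\lambda^{-1}$ occur. Hence
$$\bigcap_{\lambda\in\Lambda}\lambda\Gamma\lambda^{-1}$$
has finite index in $\Gamma$. It is normalized by $\Lambda$, and Theorem 3 is proved. ∎

# Part IV. Examples

## 7. The examples.

EXAMPLE 1: Let $\Gamma$ be a free subgroup of finite index in $PSL_2(\mathbf Z)$. The group $PGL_2(\mathbf Q)$ embeds in $\operatorname{Comm}(\Gamma)$. It commensurates both $\Gamma$ and the finitely generated group $\Lambda=PSL_2(\mathbf Z[1/p])$. But $\Lambda$ is not discrete in $PSL_2(\mathbf R)$, so it normalizes no finite index subgroup of $\Gamma$. Thus $\operatorname{AComm}(\Gamma)$ cannot be replaced in Theorems 2 and 3 by an arbitrary subgroup that contains $\Gamma$. What is missing from $PGL_2(\mathbf Q)$ is the supply of automorphisms in Lemma 2.4.

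EXAMPLE 2: For a non-abelian free group $F$ of finite rank, $\operatorname{AComm}(F)$ is commensurated by itself and contains $F$ with infinite index. So finite generation cannot be dropped from Theorem 2.

EXAMPLE 3: Let $\Gamma=S_1*S_2$, where the $S_i$ are infinite, finitely generated simple groups. This group has infinitely many ends and no proper subgroup of finite index, so $\operatorname{Comm}(\Gamma)=\operatorname{Aut}(\Gamma)$. Every outer automorphism has a unique representative that preserves the pair $\{S_1,S_2\}$. It follows that $\operatorname{Inn}(S_1)\times\operatorname{Inn}(S_2)$ is a normal subgroup of $\operatorname{Out}(\Gamma)$. Its preimage in $\operatorname{Aut}(\Gamma)$ is finitely generated and normal, and contains $\Gamma$ with infinite index. So Theorem 2 does not extend to all finitely generated groups with infinitely many ends.

## References

[1] Y. Barnea, M. Ershov, A. Le Boudec, C. D. Reid, M. Vannacci and T. Weigel, *On commensurators of free groups and free pro-$p$ groups*, arXiv:2507.04120.

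[2] L. Bartholdi and O. Bogopolski, *On abstract commensurators of groups*, J. Group Theory 13 (2010), 903–922.

[3] M. R. Bridson and R. D. Wade, *Commensurations of $\operatorname{Aut}(F_N)$ and its Torelli subgroup*, arXiv:2306.13437.

[4] P.-E. Caprace, C. D. Reid and G. A. Willis, *Locally normal subgroups of totally disconnected groups. Part II: compactly generated simple groups*, Forum Math. Sigma 5 (2017).

[5] J. L. Dyer and E. Formanek, *The automorphism group of a free group is complete*, J. London Math. Soc. (2) 11 (1975), 181–190.

[6] B. Farb and D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

[7] L. Greenberg, *Discrete groups of motions*, Canad. J. Math. 12 (1960), 415–426.

[8] A. Le Boudec, *Free abelian quotients of commensurators*, arXiv:2609.35323.

[9] A. Le Boudec and C. D. Reid, *Lattices determined by their commensurator*, preprint.

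[10] R. C. Lyndon and P. E. Schupp, *Combinatorial Group Theory*, Springer, 1977.

[11] C. Odden, *The baseleaf preserving mapping class group of the universal hyperbolic solenoid*, Trans. Amer. Math. Soc. 357 (2005), 1829–1858.

[12] J.-P. Serre, *Trees*, Springer, 1980.

[13] J. Stallings, *Group Theory and Three-Dimensional Manifolds*, Yale University Press, 1971.
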